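\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\tr}{\operatorname{tr}}

\title{Mean-field criticality for percolation on\\ solvable groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

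\begin{abstract}
We study critical Bernoulli bond percolation on Cayley graphs of solvable groups of exponential growth. We prove that, for every finite generating set, the critical two-point function belongs to $\ell^q$ for every $q>1$. It follows that the triangle condition holds, and hence that the exponents governing the susceptibility, the percolation probability and the cluster volume take their mean-field values. We also prove these results for all wreath products over an infinite base, for all linear groups of exponential growth, and for some groups of intermediate growth. They apply in particular to the lamplighter groups, the solvable Baumslag--Solitar groups and lattices in Sol, where only power-law bounds with non-sharp exponents were known.
\end{abstract}

\section{Introduction}

In \textbf{Bernoulli bond percolation}, each edge of a graph $G$ is declared open with probability $p$, independently of the others, and one studies the \textbf{clusters} formed by the open edges. In this paper $G$ is always the Cayley graph of an infinite group $\Gamma$ with respect to a finite symmetric generating set. We write $o$ for the identity, $K$ for the cluster of $o$, and $p_c$ for the threshold above which $K$ is infinite with positive probability. The \textbf{two-point function}, the \textbf{susceptibility} and the \textbf{triangle diagram} are
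\[
\tau_p(x)=\P_p(x\in K),\qquad \chi_p=\sum_{x\in\Gamma}\tau_p(x),\qquad
\nabla_p=\sum_{x,y\in\Gamma}\tau_p(x)\tau_p(x^{-1}y)\tau_p(y).
\]
Two closely related questions have guided much of the work on the critical model.

\begin{question}\label{Q:exponents}
On which graphs are the critical exponents the same as on a regular tree?
\end{question}

\begin{question}\label{Q:triangle}
On which graphs does the \textbf{triangle condition} $\nabla_{p_c}<\infty$ hold?
\end{question}

The triangle condition was introduced by Aizenman and Newman \cite{AN} as a sufficient condition for tree-like, or \emph{mean-field}, behaviour. It is expected to hold as soon as the graph has dimension greater than six; see \cite{Kozma,HutNonuni}. In particular, percolation is conjectured to have mean-field behaviour on every transitive graph of exponential growth \cite[Section 1]{HutLocality}. The nonamenable case of this conjecture was recently settled in a preprint of OpenAI \cite{OAI}. The amenable case has remained open even for the lamplighter group $\Z_2\wr\Z$.

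In this paper we prove the conjecture for all Cayley graphs of solvable groups, wreath products and linear groups. Our first theorem answers Question~\ref{Q:triangle} for these graphs.

\begin{thm}[The triangle condition]\label{thm:triangle}
Let $\Gamma$ be a finitely generated group that is either
\begin{enumerate}
\item virtually solvable and of exponential growth,
\item a wreath product $L\wr H$ with $L$ non-trivial and $H$ infinite, or
\item linear and of exponential growth.
\end{enumerate}
Then on every Cayley graph of $\Gamma$ we have that
\[
\sum_{x\in\Gamma}\tau_{p_c}(x)^q<\infty\qquad\text{for every }q>1.
\]
In particular, $\nabla_{p_c}<\infty$.
\end{thm}

The range of $q$ is optimal, since $\chi_{p_c}=\infty$. Amenable examples include the lamplighter groups $\Z_k\wr\Z^d$, the Baumslag--Solitar groups $BS(1,n)$ with $n\geq2$, and lattices in Sol. Our second theorem answers Question~\ref{Q:exponents} in the same setting. We write $\asymp$ for equality up to positive multiplicative constants.

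\begin{thm}[Critical exponents]\label{thm:exponents}
Let $\Gamma$ be as in Theorem~\ref{thm:triangle}. Then on every Cayley graph of $\Gamma$ we have that
\begin{align*}
\chi_p&\asymp(p_c-p)^{-1}&&\text{as }p\uparrow p_c,\\
\P_p(|K|=\infty)&\asymp p-p_c&&\text{as }p\downarrow p_c,\\
\P_{p_c}(|K|\geq n)&\asymp n^{-1/2}&&\text{as }n\to\infty.
\end{align*}
\end{thm}

We now compare these theorems with earlier work. On $\Z^d$, the triangle condition was proved with the lace expansion by Hara and Slade \cite{HS}, for large $d$ and for spread-out models with $d>6$, and by Fitzner and van der Hofstad \cite{FvdH} for $d\geq11$. These proofs need a small parameter, as does Schonmann's proof for highly nonamenable graphs \cite{Schonmann}. Proofs without a small parameter were found for products of two trees by Kozma \cite{Kozma}, for nonunimodular and hyperbolic graphs by Hutchcroft \cite{HutNonuni,HutHyp}, for acylindrically hyperbolic groups by Choi and Seo \cite{ChoiSeo}, and finally for all nonamenable quasi-transitive graphs in \cite{OAI}. That last paper shows that convolution by $\tau_{p_c}$ is bounded on $\ell^2$. This is false on every amenable group, where the norm of convolution by $\tau_p$ is equal to $\chi_p$. As far as we know, Theorem~\ref{thm:triangle} is the first verification of the triangle condition on an amenable transitive graph that does not rely on a small parameter.

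Much less was known for amenable groups of exponential growth. Peres, Pete and Scolnicov \cite{PPS} showed that there is no infinite critical cluster in a half-space of the lamplighter graph. Hutchcroft proved that critical clusters are finite on every transitive graph of exponential growth \cite{HutExp}, and later that $\P_{p_c}(|K|\geq n)\leq Cn^{-\delta}$ for some small $\delta>0$ depending on the graph \cite{HutLocality}. Hermon and Hutchcroft \cite{HH} proved finiteness of critical clusters on certain groups of intermediate growth, and the preprint \cite{OAIcrit} proves it whenever $p_c<1$. We use none of these results. Our argument also covers nonamenable groups, for which it gives a short new proof of the triangle condition of \cite{OAI}, but the conclusions that we claim as new concern amenable groups.

\subsection{Heights and the modular function}

Our starting point is Hutchcroft's analysis of self-avoiding walk on nonunimodular graphs \cite{HutSAW}. There the modular function of a transitive group of automorphisms serves as a height function. Walks are cut into pieces, and reversal symmetry is used to make every piece ascend. Ascending pieces can be joined by ascending connectors without losing information. The resulting supermultiplicativity, together with the finiteness of subcritical generating functions, gives upper bounds that persist at criticality.

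An amenable graph has no nonunimodular transitive group of automorphisms \cite{SW}. An amenable \emph{group}, however, can map into a nonunimodular group, and then inherits a modular function from it. Let $\F$ be a local field with absolute value $|\cdot|$, and let $\Aff(\F)$ be the group of maps $\xi\mapsto\lambda\xi+\beta$ with $\lambda\neq0$. This group is nonunimodular, and its modular function is a power of $|\lambda|$. Given a homomorphism from a group $\Gamma_0$ to $\Aff(\F)$, we write $\lambda(g)$ and $\beta(g)$ for the coefficients of the image of $g$, and call
\[
\Delta(g)=|\lambda(g)|^{-1}
\]
the associated \textbf{modular function}. We will see that a homomorphism to $\Z$ with infinitely generated kernel can play the same role, and that no height is needed at all if the random walk spreads out quickly enough.

The following theorem is our main technical result. For $S\subseteq\Gamma$ we write $\tau_p(S)=\sum_{x\in S}\tau_p(x)$, and we write $(f*g)(z)=\sum_xf(x)g(x^{-1}z)$ for convolution.

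\begin{thm}\label{thm:main}
Let $G$ be a Cayley graph of a finitely generated group $\Gamma$. Suppose that some finite-index subgroup $\Gamma_0$ of $\Gamma$ admits one of the following.
\begin{enumerate}
\item[\textup{(A)}] A homomorphism to $\Aff(\F)$, for some local field $\F$, with non-abelian image and $\Delta\not\equiv1$.
\item[\textup{(B)}] A homomorphism onto $\Z$ whose kernel is not finitely generated.
\item[\textup{(C)}] A finitely supported symmetric probability measure $\nu$ with $\nu^{*2n}(o)\leq C\exp(-cn^{7/8})$ for some $c,C>0$ and all $n\geq1$.
\end{enumerate}
Then for every $\eps>0$ there exists a constant $C_\eps$ such that
\[
\tau_{p_c}(S)\leq C_\eps|S|^\eps\qquad\text{for every finite }S\subseteq\Gamma.
\]
\end{thm}

The conclusions of Theorems~\ref{thm:triangle} and~\ref{thm:exponents} hold for every group covered by Theorem~\ref{thm:main}, as we show in Section~\ref{sec:consequences}.

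\begin{remark}
Erschler \cite{Erschler} constructed groups of intermediate growth whose F{\o}lner functions grow arbitrarily quickly. Such groups can be chosen to satisfy (C); see also the discussion in \cite{HH}. Thus there are groups of intermediate growth all of whose Cayley graphs satisfy the triangle condition.
\end{remark}

\subsection{About the proofs and organization}

Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. In Section~\ref{subsec:ascending} we follow \cite{HutSAW} to find a set of ascending elements that carries much of the susceptibility, together with connectors that can be placed injectively between such elements.

For percolation, concatenation has a difficulty that is absent for self-avoiding walk: one configuration can realize the same connection in many ways. In Section~\ref{subsec:rare} we control this by making the connectors so \emph{rare} that a cluster contains very few of them. Each ascending piece then refunds part of the cost of a connector. We iterate, using the concatenations built at one scale as the connectors of the next, and conclude that a cluster can leave any set of size $N$ at a cost of $N^{o(1)}$. The plan of amplifying the spread of an endpoint relative to its cost comes from \cite{OAI}. There the spread is measured by an operator norm, which requires nonamenability, and the gluing exchanges pieces between independent configurations. Our gluing uses only the Harris inequality.

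In Section~\ref{subsec:super} we deduce a supermultiplicative estimate for the largest mass that $\tau_p$ gives to a set of a given size, and play it against the finiteness of $\chi_p$ below $p_c$, in the manner of \cite{HutExp,HutSAW}. We pass to $p_c$ in Section~\ref{subsec:critical}. Theorems~\ref{thm:triangle} and~\ref{thm:exponents} are deduced in Section~\ref{sec:consequences}. We do not prove the conjecture for all groups of exponential growth, and in Section~\ref{sec:end} we explain what is missing.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $G$ and $\Gamma$ as in Theorem~\ref{thm:main}, and let $d$ be the degree of $G$. The letters $c$ and $C$ denote positive constants that do not depend on $p$ and may change from line to line.

We couple all values of $p$ by giving the edges independent uniform labels in $[0,1]$ and calling an edge \textbf{$p$-open} if its label is at most $p$. We write $K_p(x)$ for the $p$-cluster of $x$, and set $K_p=K_p(o)$. We use the Harris and BK inequalities \cite[Chapter 2]{Grimmett} freely. Note that the Harris inequality applies to connection events at different values of $p$, since all of them are decreasing in the labels. We have that
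\begin{equation}\label{eq:harris}
\tau_p(x^{-1})=\tau_p(x)\qquad\text{and}\qquad\tau_p(xy)\geq\tau_p(x)\tau_p(y).
\end{equation}

We need two further standard facts. First, $p\mapsto\chi_p$ is a continuous increasing bijection from $[0,p_c)$ to $[1,\infty)$; see \cite{AN,AB,DCT}. We denote its inverse by $X\mapsto p(X)$, so that
\[
\chi_{p(X)}=X.
\]
Second, the tree-graph inequalities of Aizenman and Newman \cite{AN} state that
\begin{equation}\label{eq:threepoint}
\P\bigl(x,y\in K_p(z)\bigr)\leq\sum_{w\in\Gamma}\tau_p(z^{-1}w)\tau_p(w^{-1}x)\tau_p(w^{-1}y)
\end{equation}
and that, for every integer $r\geq1$,
\begin{equation}\label{eq:moments}
\E|K_p|^r\leq(2r-3)!!\,\chi_p^{2r-1}\leq r!\,(2\chi_p^2)^r.
\end{equation}
It follows that $\E\exp(|K_p|/(4\chi_p^2))\leq2$ for $p<p_c$, and hence that
\begin{equation}\label{eq:tail}
\P\bigl(|K_p|\geq\ell\chi_p^2\bigr)\leq2e^{-\ell/4}\qquad\text{for every }\ell\geq0.
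\end{equation}

\subsection{Ascending elements}\label{subsec:ascending}

The hypotheses of Theorem~\ref{thm:main} enter only through the following lemma. One should think of $P$ as the set of ascending elements and of $\nu$ as the law of a connector.

\begin{lemma}\label{lem:ascending}
There exist a set $P\subseteq\Gamma$ that contains $o$ and is closed under multiplication, a finitely supported probability measure $\nu$ on $\Gamma$, and a pair $(\alpha,\gamma)\in\{(1,7/8),(1/2,1)\}$ such that
\begin{equation}\label{eq:mass}
\tau_p(P)\geq c\chi_p^\alpha
\end{equation}
for every $p_c/2\leq p<p_c$, and
\begin{equation}\label{eq:spread}
\|\nu*\delta_{g_1}*\nu*\delta_{g_2}*\cdots*\nu*\delta_{g_m}\|_\infty\leq C\exp(-cm^\gamma)
\end{equation}
for every $m\geq1$ and $g_1,\dots,g_m\in P$.
\end{lemma}

\begin{proof}
Let $T$ be a finite set such that each $x\in\Gamma$ can be written uniquely as $x=\bar xf$ with $\bar x\in\Gamma_0$ and $f\in T$. By \eqref{eq:harris}, for any finite sets $F_1,F_2\subseteq\Gamma$ there is a constant $C$ such that
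\begin{equation}\label{eq:finiteenergy}
\tau_p(F_1SF_2)\leq C\tau_p(S)\qquad\text{for all }S\subseteq\Gamma\text{ and }p\geq p_c/2.
\end{equation}
In cases (A) and (B) we will take $\nu=\frac12(\delta_t+\delta_{st})$ for suitable $s,t\in\Gamma_0$, and will show that the products
\[
w_\sigma=s^{\sigma_1}tg_1\,s^{\sigma_2}tg_2\cdots s^{\sigma_m}tg_m,\qquad\sigma\in\{0,1\}^m,
\]
are distinct whenever $g_1,\dots,g_m\in P$. The left-hand side of \eqref{eq:spread} is then equal to $2^{-m}$.

\medskip\noindent\textbf{Case (A).}
Let $P=\{g\in\Gamma_0:\Delta(g)\geq1\}$. Since $\Gamma=(P\cup P^{-1})T$, the estimate \eqref{eq:mass} with $\alpha=1$ follows from \eqref{eq:harris} and \eqref{eq:finiteenergy}. Choose $t$ with $\Delta(t)\geq3$. Since the image of $\Gamma_0$ is not abelian, there is a commutator $s$ with $\lambda(s)=1$ and $\beta(s)\neq0$. The identity $\beta(gg')=\beta(g)+\lambda(g)\beta(g')$ gives
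\[
\beta(w_\sigma)-\beta(w_{\sigma'})=\beta(s)\sum_{i=1}^m(\sigma_i-\sigma_i')\lambda_i,\qquad\text{where }\lambda_i=\lambda(tg_1\cdots tg_{i-1}).
\]
We have $|\lambda_{i+1}|\leq|\lambda_i|/3$. If $\sigma\neq\sigma'$, the first non-zero term of the sum is therefore larger in absolute value than all the later terms together, and so $w_\sigma\neq w_{\sigma'}$.

\medskip\noindent\textbf{Case (B).}
Let $h:\Gamma_0\to\Z$ be the homomorphism. We begin with a standard observation from the theory of \cite{BNS}. Choose $t$ with $h(t)=1$ and a finite symmetric set $Q\subseteq\ker h$ such that $Q\cup\{t\}$ generates $\Gamma_0$. The sets $Q_j=t^jQt^{-j}$, $j\in\Z$, together generate $\ker h$. Let $B=\langle Q_j:j\geq0\rangle$ and $B'=\langle Q_j:j\leq0\rangle$. If both $Q_{-1}\subseteq B$ and $Q_1\subseteq B'$, then for large $R$ the group $\langle Q_0,\dots,Q_R\rangle$ contains $Q_{-1}$ and $Q_{R+1}$. It is then normalized by $t$ and hence equal to $\ker h$, contrary to our assumption. Replacing $(h,t)$ by $(-h,t^{-1})$ if necessary, we may therefore choose $s\in Q$ with $t^{-1}st\notin B$.

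Let $P=\bigcup_{j\geq0}Bt^j$. This set contains $o$, $s$ and $t$, and is closed under multiplication since $tBt^{-1}\subseteq B$. The sets $tP$ and $stP$ are disjoint. Indeed, if $tbt^j=stb't^{j'}$ with $b,b'\in B$, then $j=j'$ and $t^{-1}st=bb'^{-1}\in B$. If $\sigma\neq\sigma'$, then cancelling the factors that precede the first disagreement turns one of $w_\sigma,w_{\sigma'}$ into an element of $tP$ and the other into an element of $stP$. Thus $w_\sigma\neq w_{\sigma'}$.

It remains to prove \eqref{eq:mass} with $\alpha=1/2$. Call $h(\bar x)$ the height of $x\in\Gamma$. As $(x,y)$ ranges over adjacent pairs in $G$, the element $\bar x^{-1}\bar y$ takes finitely many values, so that each of them is a word of length at most some constant $r$ in $Q\cup\{t,t^{-1}\}$. By induction on its length, a word in these letters represents an element of $P$ if $h$ is non-negative on all its prefixes. Hence, if a path from $v$ to $x$ has no vertex lower than $v$, then $t^r\bar v^{-1}\bar x\in P$, and so
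\[
v^{-1}x\in P^+:=T^{-1}t^{-r}PT.
\]
We now cut an open simple path from $o$ to $x$ at a lowest vertex $v$, as in the first step of the Hammersley--Welsh decomposition \cite{HW,HutSAW}. The BK inequality gives
\[
\tau_p(x)\leq\sum_{v\in\Gamma}\tau_p(v^{-1})\tau_p(v^{-1}x)\one\bigl(v^{-1}\in P^+,\ v^{-1}x\in P^+\bigr).
\]
Summing over $x$ and using \eqref{eq:finiteenergy}, we obtain that $\chi_p\leq\tau_p(P^+)^2\leq C\tau_p(P)^2$.

\medskip\noindent\textbf{Case (C).}
Take $P=\Gamma$ and the given measure $\nu$. Regard finitely supported functions as convolution operators in the von Neumann algebra of $\Gamma$, which has the trace $\tr f=f(o)$. The noncommutative H\"older inequality \cite{FK} states that $|\tr(A_1\cdots A_m)|\leq\prod_i(\tr|A_i|^m)^{1/m}$. Since each $\delta_g$ is unitary and $\nu$ is self-adjoint, for even $m$ and every $z\in\Gamma$ we get
\[
(\nu*\delta_{g_1}*\cdots*\nu*\delta_{g_m})(z)=\tr\bigl(\nu*\delta_{g_1}*\cdots*\nu*\delta_{g_mz^{-1}}\bigr)\leq\tr|\nu|^m=\nu^{*m}(o).
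\]
Odd $m$ follow since convolution with a probability measure does not increase the supremum norm.
\end{proof}

Taking every $g_i=o$ in \eqref{eq:spread} shows that $\Gamma$ has superpolynomial growth. Since $p_c<1$ on every transitive graph of superlinear growth \cite{DGRSY}, we have $0<p_c<1$.

\subsection{Concatenation through rare connectors}\label{subsec:rare}

The goal of this subsection is the following proposition, which is the heart of the proof.

\begin{prop}\label{prop:escape}
For every $\eps>0$ and all sufficiently large $N$, every set $A\subseteq\Gamma$ with $|A|\leq N$ satisfies
\[
\tau_{p(N^\eps)}(\Gamma\setminus A)\geq N^{-\eps}.
\]
\end{prop}

We first prove a concatenation lemma, which is valid on every Cayley graph. It joins $p'$-connections by rare $p$-connections, where $p<p'$. Its point is that the loss at each junction is governed by $\chi_p$ and not by the much larger quantity $\chi_{p'}$. We write $f_+=\max\{f,0\}$.

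\begin{lemma}\label{lem:rare}
Fix integers $a,k\geq2$ and $D\geq1$, and let $b=2a+3$. The following holds for all sufficiently large $X$. Let $p=p(X)$, $p'=p(X^a)$ and $\ell=\lceil\log^2X\rceil$. If $0\leq f\leq\tau_p$ and $\|f\|_1\leq X^{-b}$, then
\[
\Bigl\|\bigl((f*\tau_{p'})^{*k}-(\ell^3X^4)^k\,\tau_{p'}\bigr)_+\Bigr\|_1\leq X^{-D}.
\]
\end{lemma}

\begin{proof}
Mark each ordered pair $(x,y)\in\Gamma^2$ with probability $f(x^{-1}y)/\tau_p(x^{-1}y)$, independently of the other pairs and of the edge labels. Call $(x,y)$ a \textbf{connector} if it is marked and $y\in K_p(x)$. This event has probability $f(x^{-1}y)$. Let $Z$ be the number of connectors contained in $K_{p'}$.

For each $z\in\Gamma$ we have that
\[
(f*\tau_{p'})^{*k}(z)=\sum\prod_{i=1}^kf(x_i^{-1}y_i)\,\tau_{p'}(y_i^{-1}x_{i+1}),
\]
where the sum is over sequences $x_1,y_1,\dots,x_k,y_k,x_{k+1}$ with $x_1=o$ and $x_{k+1}=z$. By the Harris inequality, applied to the labels and the marks together, each term is at most the probability that $(x_i,y_i)$ is a connector and $x_{i+1}\in K_{p'}(y_i)$ for every $i$. On this event, $z$ and all $k$ connectors lie in $K_{p'}$. Since the sequence is determined by $z$ and its connectors, we deduce that
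\[
(f*\tau_{p'})^{*k}(z)\leq\E\bigl[Z^k\one(z\in K_{p'})\bigr]\leq(\ell^3X^4)^k\tau_{p'}(z)+\E\bigl[Z^k\one(z\in K_{p'},\,Z>\ell^3X^4)\bigr].
\]
We have $Z\leq|K_{p'}|^2$. By Cauchy--Schwarz and \eqref{eq:moments}, the sum over $z$ of the last term is at most
\[
\E\bigl[|K_{p'}|^{2k+1}\one(Z>\ell^3X^4)\bigr]\leq C_kX^{a(4k+2)}\,\P(Z>\ell^3X^4)^{1/2}.
\]
It therefore suffices to show that $\P(Z>\ell^3X^4)$ decays faster than every power of $X$, uniformly in $f$.

Call a set of vertices \textbf{large} if it has more than $\ell X^2$ elements, and \textbf{active} if it contains both coordinates of a marked pair. Both properties pass to supersets. By \eqref{eq:tail}, $K_p$ is large with probability at most $2e^{-\ell/4}$. Translating by $x^{-1}$, we also have that
\begin{align*}
\P(K_p\text{ is active and not large})&\leq\sum_{x,y}\P\bigl((x,y)\text{ is a connector},\ o\in K_p(x),\ |K_p(x)|\leq\ell X^2\bigr)\\
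&=\sum_y\E\Bigl[|K_p|\,\one\bigl((o,y)\text{ is a connector},\ |K_p|\leq\ell X^2\bigr)\Bigr]\leq\ell X^2\|f\|_1.
\end{align*}
Thus the probability $\pi$ that $K_p$ is active satisfies $\pi\leq\ell X^{-2a-1}+2e^{-\ell/4}$.

We explore $K_{p'}$ one $p$-cluster at a time, starting with $C_1=K_p$. Suppose that we have revealed $C_1,\dots,C_i$, the labels of all edges touching them, and the marks of the pairs inside each of them. If no $p'$-open edge leaves their union, we stop. Otherwise we take the first such edge in a fixed enumeration, let $v$ be its outer endpoint, and set $C_{i+1}=K_p(v)$. No edge leaving $C_1\cup\dots\cup C_i$ is $p$-open. Hence $C_{i+1}$ is the $p$-cluster of $v$ in the subgraph induced on the complement, where no labels or marks have been revealed. Given the past, $C_{i+1}$ is therefore large with probability at most $2e^{-\ell/4}$ and active with probability at most $\pi$.

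Let $n=\lceil\ell X^{2a}\rceil$, so that $n\pi\leq1/2$ for large $X$. Suppose that $|K_{p'}|\leq n$, that none of the first $n$ explored clusters is large, and that fewer than $\ell$ of them are active. Every connector lies in a single active $p$-cluster, so in this case $Z\leq\ell(\ell X^2)^2$. Using \eqref{eq:tail} at $p'$, we conclude that
\[
\P(Z>\ell^3X^4)\leq2e^{-\ell/4}+2ne^{-\ell/4}+\binom n\ell\pi^\ell\leq4ne^{-\ell/4}+2^{-\ell}.
\]
Since $\ell\geq\log^2X$, this decays faster than every power of $X$.
\end{proof}

We now iterate Lemma~\ref{lem:rare}. Each step multiplies the number of copies of $\nu$ by $k$, but multiplies the logarithm of the cost only by $a<k$.

\begin{proof}[Proof of Proposition~\ref{prop:escape}]
Let $P$, $\nu$, $\alpha$ and $\gamma$ be as in Lemma~\ref{lem:ascending}. Take $(a,k)=(20,31)$ if $\alpha=1$ and $(a,k)=(40,49)$ if $\alpha=1/2$, and let $b=2a+3$. In both cases
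\begin{equation}\label{eq:numerology}
k(b-\alpha a+4)<ab\qquad\text{and}\qquad\theta:=\frac{\log a}{\log k}<\gamma.
\end{equation}
Indeed, in the first case these inequalities read $837<860$ and $20^8<31^7$, and in the second they read $3283<3320$ and $40<49$.

Let $J$ be a large integer and let $m=k^J$. For $0\leq j\leq J$ set $X_j=m^{a^j}$ and $p_j=p(X_j)$, so that $X_{j+1}=X_j^a$ and $p_j\geq p_c/2$. By \eqref{eq:mass}, the probability measures $\rho_j=\tau_{p_j}\one_P/\tau_{p_j}(P)$ satisfy
\begin{equation}\label{eq:rho}
\rho_j\leq CX_j^{-\alpha}\tau_{p_j}.
\end{equation}
Define probability measures $\mu_j$ by
\[
\mu_0=\nu\qquad\text{and}\qquad\mu_{j+1}=(\mu_j*\rho_{j+1})^{*k}.
\]
Since $P$ is closed under multiplication, $\mu_J$ is a mixture of measures $\nu*\delta_{g_1}*\cdots*\nu*\delta_{g_m}$ with $g_1,\dots,g_m\in P$. It follows from \eqref{eq:spread} that
\begin{equation}\label{eq:muJ}
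\|\mu_J\|_\infty\leq C\exp(-cm^\gamma).
\end{equation}

We claim that, when $J$ is large, the errors
\[
e_j=\bigl\|(\mu_j-X_j^b\tau_{p_j})_+\bigr\|_1
\]
satisfy $e_0=0$ and $e_{j+1}\leq ke_j+1/m$ for all $0\leq j<J$. The first statement holds because $\tau_{p_c/2}$ is bounded below on the finite support of $\nu$. For the second, write $X=X_j$ and let
\[
\tilde\mu=\min\{\mu_j,X^b\tau_{p_j}\},\qquad f=X^{-b}\tilde\mu,\qquad\psi=(\tilde\mu*\rho_{j+1})^{*k}.
\]
Since $\|\tilde\mu\|_1=1-e_j$, we have that $\psi\leq\mu_{j+1}$ and
\[
\|\mu_{j+1}-\psi\|_1=1-(1-e_j)^k\leq ke_j.
\]
On the other hand, \eqref{eq:rho} implies that
\[
\psi\leq\bigl(CX^{b-\alpha a}\bigr)^k(f*\tau_{p_{j+1}})^{*k}.
\]
The function $f$ satisfies the hypotheses of Lemma~\ref{lem:rare}, which we apply with $D=ab+1$. By \eqref{eq:numerology} we have $(CX^{b-\alpha a}\ell^3X^4)^k\leq X^{ab}$ for large $X$, and hence
\[
\bigl\|(\psi-X^{ab}\tau_{p_{j+1}})_+\bigr\|_1\leq X^{ab}X^{-ab-1}\leq1/m.
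\]
Since $X^{ab}=X_{j+1}^b$, the claim follows. We deduce that
\[
e_J\leq\frac{1+k+\dots+k^{J-1}}{m}\leq\frac1{k-1}\leq\frac14.
\]

Given $N$, let $J$ be minimal such that the right-hand side of \eqref{eq:muJ} is at most $1/(4N)$. Then $J\to\infty$ as $N\to\infty$, and $m=O((\log N)^{1/\gamma})$. If $|A|\leq N$, then
\[
X_J^b\,\tau_{p_J}(\Gamma\setminus A)\geq\mu_J(\Gamma\setminus A)-e_J\geq\frac12.
\]
Finally, $\log X_J=m^\theta\log m=o(\log N)$ because $\theta<\gamma$. Thus for large $N$ we have $2X_J^b\leq N^\eps$, and in particular $p_J\leq p(N^\eps)$. This proves the proposition.
\end{proof}

\subsection{A supermultiplicative estimate}\label{subsec:super}

For $p\in[0,1]$ and integers $N\geq1$, define
\[
M_p(N)=\sup\bigl\{\tau_p(S):S\subseteq\Gamma,\ |S|\leq N\bigr\},
\]
so that $1\leq M_p(N)\leq\min\{N,\chi_p\}$. Theorem~\ref{thm:main} asserts that $M_{p_c}(N)=N^{o(1)}$. The next lemma takes the place of the supermultiplicativity of bridges in \cite[Lemma 2.1]{HutSAW}.

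\begin{lemma}\label{lem:super}
For every $\eps\in(0,1)$ there exists $N_0$ such that
\[
M_p(N)^2\leq N^\eps M_p(N^{10})
\]
for every $N\geq N_0$ and $p\in[0,1]$.
\end{lemma}

\begin{proof}
Let $\delta=\eps/7$ and $p_*=p(N^\delta)$. Below, $N$ is large in a way that depends only on $\eps$ and $G$. If $p\leq p_*$ then $M_p(N)\leq N^\delta$ and the claim is trivial, so we assume that $p>p_*$. Fix a non-empty set $S$ with $|S|\leq N$, and define
\[
U=\bigl\{g\in\Gamma:\tau_{p_*}(g)\geq1/(2N^2)\bigr\}\qquad\text{and}\qquad A=S^{-1}SUSS^{-1}.
\]
Then $o\in A$, $|U|\leq2N^{2+\delta}$ and $|A|\leq N^7$. Let $W$ be the set of vertices outside $A$ that have a neighbour in $A$, so that $|W|\leq dN^7\leq N^8$. Every path from $o$ to $\Gamma\setminus A$ visits $W$, so the BK inequality gives $\tau_{p_*}(\Gamma\setminus A)\leq\tau_{p_*}(W)\chi_{p_*}$. Proposition~\ref{prop:escape}, applied with $N^7$ and $\delta/7$, then yields that
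\begin{equation}\label{eq:W}
\tau_{p_*}(W)\geq N^{-2\delta}.
\end{equation}

Let $z\in SWS$. Since $W$ is disjoint from $A$, we have $z\notin SUS$. This means that $x^{-1}y\notin U$ for every $x\in S$ and $y\in zS^{-1}$. By a union bound, $S$ is joined to $zS^{-1}$ by a $p_*$-open path with probability at most $1/2$.

Let $\ell=\lceil\log^2N\rceil$. By the BK inequality, the probability that at least $\ell$ distinct $p_*$-clusters meet both $S$ and $zS^{-1}$ is at most $2^{-\ell}$. By \eqref{eq:tail}, the probability that some $p_*$-cluster meeting $S$ has more than $\ell N^{2\delta}$ vertices is at most $2Ne^{-\ell/4}$. Hence the number $Z_z$ of pairs $(x,y)\in S\times zS^{-1}$ with $y\in K_{p_*}(x)$ satisfies
\[
\P\bigl(Z_z>\ell^3N^{4\delta}\bigr)\leq2^{-\ell}+2Ne^{-\ell/4}\leq N^{-12}.
\]
Since $p_*<p$ and $Z_z\leq N^2$, the Harris inequality gives
\[
\sum_{x\in S}\sum_{y\in zS^{-1}}\tau_p(x)\tau_{p_*}(x^{-1}y)\tau_p(y^{-1}z)\leq\E\bigl[Z_z\one(z\in K_p)\bigr]\leq\ell^3N^{4\delta}\tau_p(z)+N^{-10}.
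\]
We sum this over the at most $N^{10}$ elements $z$ of $SWS$. Each $(x,w,x')\in S\times W\times S$ contributes its own term on the left, with $y=xw$ and $z=xwx'$. Thus
\[
\tau_p(S)^2\,\tau_{p_*}(W)\leq\ell^3N^{4\delta}M_p(N^{10})+1\leq N^{5\delta}M_p(N^{10}),
\]
and the lemma follows from \eqref{eq:W}.
\end{proof}

\begin{corollary}\label{cor:subcritical}
For every $\eta>0$ there exists a constant $C_\eta$ such that
\[
M_p(N)\leq C_\eta(N\chi_p)^\eta\qquad\text{for every }p<p_c\text{ and }N\geq1.
\]
\end{corollary}

\begin{proof}
Choose $j\geq1$ with $2^{-j}\leq\eta$, and then $\eps\in(0,1)$ with $5^j\eps\leq\eta$. For $N\geq N_0(\eps)$, applying Lemma~\ref{lem:super} $j$ times gives
\[
M_p(N)\leq N^{\frac\eps2(1+5+\dots+5^{j-1})}M_p\bigl(N^{10^j}\bigr)^{2^{-j}}\leq N^\eta\chi_p^\eta.
\]
For smaller $N$ we use the bound $M_p(N)\leq N$.
\end{proof}

\subsection{Passing to the critical point}\label{subsec:critical}

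To remove the factor $\chi_p^\eta$ from Corollary~\ref{cor:subcritical} we need power-law bounds, with any exponents. For groups of exponential growth, bounds of this kind go back to \cite{HutLocality}. We derive them directly from the corollary, which also covers case (C). The two arguments are variations on those of \cite{AN,Newman,HutTriangle}.

\begin{lemma}\label{lem:power}
There exists a constant $C$ such that
\[
\chi_p\leq C(p_c-p)^{-4/3}\qquad\text{and}\qquad\P(|K_{p_c}|\geq n)\leq Cn^{-1/6}
\]
for every $p<p_c$ and $n\geq1$.
\end{lemma}

\begin{proof}
Let $p<p_c$. The $N$th largest value of $\tau_p$ is at most $M_p(N)/N$. Corollary~\ref{cor:subcritical} with $\eta=1/16$ therefore gives $\|\tau_p\|_{4/3}\leq C\chi_p^{1/16}$, and by Young's inequality
\begin{equation}\label{eq:square}
\tau_p^{*4}(o)\leq\|\tau_p\|_{4/3}^4\leq C\chi_p^{1/4}.
\end{equation}

Let $K'_p(z)$ be the $p$-cluster of $z$ in an independent configuration, and let $Y_z=|K_p\cap K'_p(z)|$. We claim that
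\begin{equation}\label{eq:sprinkle}
\tau_{p'}(z)\geq(p'-p)\P(Y_z>0)\qquad\text{for every }p'\in(p,1].
\end{equation}
To see this, condition on $K_p=A$. There is nothing to prove if $z\in A$. Otherwise, consider the event that $z$ is joined to a neighbour of $A$ by a $p$-open path avoiding $A$. This event is independent of $\{K_p=A\}$ and has probability at least $\P(K'_p(z)\cap A\neq\emptyset)$. When it occurs, some $p$-closed edge joins $A$ to $K_p(z)$. Given the set of $p$-open edges, the first such edge is $p'$-open with probability at least $p'-p$. This proves \eqref{eq:sprinkle}.

We have $\sum_z\E Y_z=\chi_p^2$, while two applications of \eqref{eq:threepoint} give
\[
\sum_z\E Y_z^2\leq\sum_{x,y}\P(x,y\in K_p)\,\chi_p\,\tau_p^{*2}(x^{-1}y)\leq\chi_p^2\,\tau_p^{*4}(o).
\]
By Cauchy--Schwarz and \eqref{eq:square}, it follows that $\sum_z\P(Y_z>0)\geq c\chi_p^{7/4}$. Summing \eqref{eq:sprinkle} over $z$ with $p=p(X)$ and $p'=p(2X)$, we get $p(2X)-p(X)\leq CX^{-3/4}$. Adding these bounds for $X,2X,4X,\dots$ gives $p_c-p(X)\leq CX^{-3/4}$, which is the first claim.

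For the second claim, let $n$ be large and let $p=p_c-n^{-1/2}$. An exploration of the cluster of $o$ decides whether it has at least $n$ vertices after querying at most $dn$ edges. This event is therefore a fixed function of $dn$ independent Bernoulli variables. Applying Cauchy--Schwarz to their likelihood ratio, we obtain that
\[
\P(|K_{p_c}|\geq n)^2\leq\P(|K_p|\geq n)\left(1+\frac{(p_c-p)^2}{p(1-p)}\right)^{dn}\leq\frac{C\chi_p}{n}\leq Cn^{-1/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N\geq2$, $n=N^6$ and $p=(1-1/n)p_c$. If $x\in K_{p_c}$ and $|K_{p_c}|\leq n$, then $o$ is joined to $x$ by a $p_c$-open path of length at most $n$. Given the set of $p_c$-open edges, the first such path is $p$-open with probability at least $(1-1/n)^n\geq1/4$. Hence, by Lemma~\ref{lem:power},
\[
\tau_{p_c}(x)\leq4\tau_p(x)+\P(|K_{p_c}|>n)\leq4\tau_p(x)+C/N.
\]
The same lemma gives $\chi_p\leq CN^8$. It follows from Corollary~\ref{cor:subcritical} that
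\[
M_{p_c}(N)\leq4M_p(N)+C\leq C_\eta N^{9\eta}
\]
for every $\eta>0$, as required.
\end{proof}

\section{The triangle condition and critical exponents}\label{sec:consequences}

\subsection{Verifying the hypotheses}

We need two results from algebra. The first is due to Groves \cite{Groves}; see Breuillard \cite{Breuillard} for this formulation. It states that if a finitely generated solvable group is not virtually nilpotent, then some finite-index subgroup has a homomorphism to the affine group of a field whose image is not virtually nilpotent. The second is a lemma of Tits \cite[Lemma 4.1]{Tits}. It states that if a non-zero element $\lambda$ of a finitely generated field is not a root of unity, then the field embeds in a local field in which $|\lambda|\neq1$.

\begin{lemma}\label{lem:groups}
Every group in Theorem~\ref{thm:triangle} satisfies the hypothesis of Theorem~\ref{thm:main}.
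\end{lemma}

\begin{proof}
\textbf{Solvable groups.} Suppose that $\Gamma$ is virtually solvable and has exponential growth. By the theorem of Groves, some finite-index subgroup $\Gamma_0$ maps to an affine group with an image that is not virtually nilpotent, and in particular is not abelian. Since $\Gamma_0$ is finitely generated, we may take the field to be finitely generated. If every $\lambda(g)$ were a root of unity, then $\lambda(\Gamma_0)$ would be finite and the image would be virtually abelian. So some $\lambda(g)$ is not a root of unity, and (A) follows from the lemma of Tits.

\medskip\noindent\textbf{Linear groups.} By the Tits alternative \cite{Tits}, a finitely generated linear group is either virtually solvable or nonamenable. In the latter case, the return probabilities of simple random walk decay exponentially by Kesten's theorem \cite{Kesten}, so that (C) holds.

\medskip\noindent\textbf{Wreath products.} Let $\Gamma=L\wr H$. Suppose first that $H$ is virtually nilpotent. Since $H$ is infinite, some finite-index subgroup $H_0$ has a homomorphism onto $\Z$, with kernel $H_1$, say. The preimage $\Gamma_0$ of $H_0$ in $\Gamma$ then maps onto $\Z$ with kernel $(\bigoplus_HL)\rtimes H_1$. In a finitely generated subgroup of this kernel, all lamp configurations are supported on a fixed finite union of $H_1$-orbits in $H$. There are infinitely many such orbits, so that (B) holds.

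Suppose now that $H$ is not virtually nilpotent. We verify (C) by a standard argument; compare \cite{PSC}. By Gromov's theorem \cite{Gromov}, in the form proved in \cite{vdDW}, the ball of radius $r$ in $H$ has at least $cr^{14}$ elements. The isoperimetric inequality of Coulhon and Saloff-Coste \cite{CSC} then gives $|\partial A|\geq c|A|^{13/14}$ for every finite $A\subseteq H$. By Cheeger's inequality, simple random walk on $H$ stays in $A$ for $n$ steps with probability at most $|A|^{1/2}\exp(-cn|A|^{-1/7})$. There are at most $C^r$ connected sets of size at most $r$ containing the identity. Hence the number $R_n$ of vertices visited in the first $n$ steps satisfies
\[
\E\,2^{-R_n}\leq2^{-r}+C^rr^{1/2}\exp(-cnr^{-1/7})\qquad\text{for every }r\geq1.
\]
Taking $r$ to be a small multiple of $n^{7/8}$ gives $\E\,2^{-R_n}\leq C\exp(-cn^{7/8})$.

Let $\kappa$ be the step distribution of this walk, and let $s$ be a non-trivial element of the copy of $L$ at the identity of $H$. Set $\zeta=\frac12\delta_o+\frac14\delta_s+\frac14\delta_{s^{-1}}$ and $\nu=\zeta*\kappa*\zeta$. Given the trajectory in $H$ of the $\nu$-walk, the lamps at the visited vertices are independent, and each is trivial with probability at most $1/2$. Thus $\nu^{*n}(o)\leq\E\,2^{-R_n}$, and (C) holds.
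\end{proof}

\subsection{Polygon diagrams and exponents}

\begin{proof}[Proof of Theorems~\ref{thm:triangle} and~\ref{thm:exponents}]
By Lemma~\ref{lem:groups}, it suffices to treat a group satisfying the hypothesis of Theorem~\ref{thm:main}. That theorem shows that the $N$th largest value of $\tau_{p_c}$ is at most $C_\eps N^{\eps-1}$ for every $\eps>0$. Hence $\tau_{p_c}\in\ell^q(\Gamma)$ for every $q>1$. By Young's inequality,
\[
\tau_{p_c}^{*r}(o)\leq\|\tau_{p_c}\|_{r/(r-1)}^r<\infty\qquad\text{for every }r\geq2.
\]
Thus all polygon diagrams converge at $p_c$. The case $r=3$ is the triangle condition.

Every Cayley graph is unimodular and transitive. On any such graph, the triangle condition implies the three estimates of Theorem~\ref{thm:exponents}. This is due to Aizenman and Newman \cite{AN} and Barsky and Aizenman \cite{BA}; see \cite{HutTriangle} for a proof in this generality.
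\end{proof}

\section{Remarks and open problems}\label{sec:end}

\subsection{General groups of exponential growth}

Our results fall short of the conjecture for all transitive graphs of exponential growth. On any group of exponential growth, the return probabilities of simple random walk are at most $C\exp(-cn^{1/3})$, and the exponent $1/3$ cannot be improved in general \cite{Woess}. Thus \eqref{eq:mass} and \eqref{eq:spread} always hold with $P=\Gamma$, $\alpha=1$ and $\gamma=1/3$. The only step that then fails is the inequality $\theta<\gamma$ in \eqref{eq:numerology}, since our iteration gives $\theta=\log20/\log31\approx0.872$. We have not optimized this value, but we do not see how to bring it below $1/3$ with rare connectors alone. The heights in (A) and (B) avoid the problem by raising $\gamma$ to $1$.

\subsection{Questions}

\begin{question}
Can the iteration in the proof of Proposition~\ref{prop:escape} be replaced by one in which $\theta$ is arbitrarily small?
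\end{question}

A positive answer would give the triangle condition for every group of growth at least $\exp(r^c)$ with $c>0$, including the Grigorchuk group.

\begin{question}
In the setting of Theorem~\ref{thm:main}, is $M_{p_c}(N)$ bounded by a power of $\log N$? What is its order of growth on the lamplighter group $\Z_2\wr\Z$?
\end{question}

\begin{question}
Does every finitely generated elementary amenable group of exponential growth satisfy the hypothesis of Theorem~\ref{thm:main}?
\end{question}

\end{document}
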